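\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\fR}{\mathbb{R}}
\newcommand{\fC}{\mathbb{C}}
\newcommand{\fZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Arbitrary dynamics of Lorenz renormalization]{Realization of arbitrary interval dynamics by Lorenz renormalization}
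\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every critical order $\rho>1$, the renormalization operator for Lorenz maps can approximate any smooth interval map inside a single stationary topological class. In particular, one class can contain arbitrarily many attracting fixed points, or a horseshoe. For every $\rho>1$ we also exhibit classes with no fixed point.
\end{abstract}
\maketitle

\section{Introduction}

The flows found by E. N. Lorenz \cite{Lor} have a saddle whose two unstable separatrices keep returning close to it. In the geometric model of \cite{GuW}, the return map to a cross-section contracts an invariant foliation, and the quotient is an interval map with two increasing branches. Near the discontinuity both branches behave like $|x|^\rho$. The exponent is a ratio of eigenvalues of the saddle, so it need not be an integer. We consider the contracting case $\rho>1$, which goes back to \cite{ACT}.

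\begin{definition}
A \emph{Lorenz map} of exponent $\rho>1$ on $[-1,r]$, $r>0$, is a pair $F=(f,g)$ of maps $f:[-1,0]\to[-1,r]$ and $g:[0,r]\to[-1,r]$ of the form
$$f(x)=r-U^{-1}(|x|^\rho),\qquad g(x)=-1+V^{-1}(x^\rho),$$
where $U$ and $V$ are increasing $C^2$-diffeomorphisms which fix $0$.
\end{definition}

We code orbits by writing $0$ for a negative point and $1$ for a positive one. Let $w=(\alpha,\beta)$ be a pair of finite words, $\alpha=01\ldots$ and $\beta=10\ldots$. The map $F$ is \emph{renormalizable of type $w$} if there is an interval $C=[-\lambda,\lambda\hat r]\subset(-1,r)$ whose negative and positive parts follow $\alpha$ and $\beta$, respectively, until their first return to $C$, and if the return map, rescaled by $\lambda^{-1}$, is a Lorenz map on $[-1,\hat r]$. This map is the \emph{renormalization} $RF$. We denote by $\cT_w$ the set of maps that can be renormalized infinitely often with type $w$. They all have the same kneading invariant, and we call $\cT_w$ a \emph{topological class}, as in \cite{Win2}.

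A type is \emph{prime} if its words are not concatenations $\alpha=\alpha_0\beta_0\ldots$, $\beta=\beta_0\alpha_0\ldots$ of the words of a shorter type. By \cite[Lemma 3.2]{MM}, a renormalization of prime type is the first renormalization of the map, and not a later one.

Martens and de Melo conjectured that $\cT_w$ contains a unique fixed point of $R$, which attracts the whole class \cite[Conjecture 1.16]{MM}. Winckler conjectured that for bounded combinatorics the limit set of $R$ is a hyperbolic horseshoe coded by the types \cite[Conjecture 2.10]{Win1}. He also proved, with computer assistance, that there is a hyperbolic fixed point of type $(01,100)$ for $\rho=2$. Gaidashev and Winckler \cite{GaW} constructed a fixed point of this type for every $\rho>1$, and proposed to develop, for all types, a theory parallel to the unimodal one. Real bounds and periodic points have been obtained for certain \emph{monotone} types $(01^i,10^j)$ in \cite{MW1} and \cite{Gai}, and complex bounds have been derived from real ones in \cite{GG}.

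Martens and Winckler then found that renormalizations can degenerate, with $r$ approaching $0$ or $\infty$ \cite{MW2}, \cite{MW3}. For long monotone types this is caused by a third unstable direction, which lies inside $\cT_w$. The Lorenz Renormalization Conjecture \cite{Win2} takes this into account and lists three possible phase portraits for $R$ on $\cT_w$. Each has exactly one fixed point, which is hyperbolic, and in each of them every orbit converges to the fixed point, converges to a cycle of period two, or degenerates.

In this paper we show that no finite list of phase portraits is possible, even for analytic maps with a priori bounds.

\begin{mainthm}
Let $\rho>1$, $k\ge1$ and $\varepsilon>0$. Let $G$ be any smooth map of a compact interval $I\subset(0,\infty)$ into its interior. Then there are a prime type $w$ and an $R$-invariant open set of analytic maps in $\cT_w$, with coordinates $r\in\Int I$ and $\zeta$ in the unit ball of a Banach space, on which $R$ is $\varepsilon$-close in $C^k$ to
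$$(r,\zeta)\mapsto(G(r),0).$$
\end{mainthm}

The precise statement is Theorem A in Section \ref{results}. It implies that for every exponent, including $\rho=2$, one class can contain arbitrarily many fixed points with different scaling factors, each attracting an open subset of the class. It can also contain attracting cycles of any period, or a compact invariant set on which $R$ has positive entropy. For a dense set of exponents there are non-hyperbolic fixed points. These consequences form Theorem B. By a separate argument we show in Theorem C that for every $\rho>1$ some classes have no fixed point at all. Thus the existence and the uniqueness predicted by the conjectures above both fail for every exponent.

We work with the inverse branches, as in \cite{Eps} and \cite{GaW}. We also use the observation of \cite{MW1} and \cite{MW3} that long return times make the diffeomorphic parts of $RF$ almost linear, so that $r$ is the only essential variable within a class. The new ingredient is a way to prescribe the motion of $r$. One critical orbit starts with a long stay near a repelling fixed point of multiplier $1/\theta(r)$. Every later stay that is shorter by $i$ steps contributes a fixed power of $1-\theta(r)^i$ to a derivative. The combinatorics decides how often each critical orbit makes such a stay, and the integer combinations of the functions $\log(1-\theta^i)$ are dense.

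The conclusion resembles the universal dynamics found in Newhouse domains \cite{Tur}, although here the system with arbitrary dynamics is the renormalization operator itself. Our types are long and not monotone. Theorems A and B describe an open part of the class and make no claim about the rest of it.

\section{Renormalization of the inverse branches}\label{operator}

Put $s=1/\rho$. The inverse branches of $F$ are
$$Z(y)=f^{-1}(y)=-U(r-y)^s,\qquad W(y)=g^{-1}(y)=V(1+y)^s.$$
We write $a=U'(0)$ and $b=V'(0)$, and use hats for objects associated with $RF$.

Delete the first letter of $\alpha$, replace each remaining $0$ by $Z$ and each $1$ by $W$, and compose these maps in the order written. Call the result $\Psi$, and define $\Phi$ from $\beta$ in the same way. If $F$ is renormalizable of type $w$, then $\lambda\hat Z(y)=Z(\Psi(\lambda y))$ and $\lambda\hat W(y)=W(\Phi(\lambda y))$. Equivalently,
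\begin{gather}
\label{ends} \Psi(\lambda\hat r)=r,\qquad \Phi(-\lambda)=-1,\\
\label{UV} \hat U(z)=\lambda^{-\rho}U\big(r-\Psi(\lambda(\hat r-z))\big),\qquad
\hat V(z)=\lambda^{-\rho}V\big(1+\Phi(\lambda(z-1))\big).
\end{gather}
Differentiation at $z=0$ gives
\begin{equation}\label{ab}
\hat a=\lambda^{1-\rho}a\,\Psi'(\lambda\hat r),\qquad \hat b=\lambda^{1-\rho}b\,\Phi'(-\lambda).
\end{equation}
So renormalization multiplies $a/b$ by $\Psi'(\lambda\hat r)/\Phi'(-\lambda)$.

The maps in the Main Theorem will be close to the \emph{model maps}
\begin{equation}\label{model}
f(x)=r-(1+r)|x|^\rho,\qquad g(x)=(x/r)^\rho-1,
\end{equation}
for which $f(-1)=-1$ and $g(r)=0$. Here $U$ and $V$ are linear, $a=1/(1+r)$ and $b=r^\rho$. Thus $\log(a/b)=h(r)$, where
$$h(r)=-\log(1+r)-\rho\log r.$$
The function $h$ is a diffeomorphism of $(0,\infty)$ onto $\fR$. To prescribe $\hat r$ as a function of $r$, we therefore have to prescribe $\Psi'/\Phi'$.

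\section{Preliminaries}

\subsection{Linearization}\label{linear}

Fix a compact interval $I\subset(0,\infty)$ and put $M=4(1+\max I)$. Let $\cE_\fC$ be the Banach space of pairs $\zeta=(\xi,\eta)$ of bounded holomorphic functions on $\{|z|<M\}$ which vanish at $0$, with the supremum norm. Let $\cE$ consist of the pairs that are real on the real line. Products of spaces carry the maximum norm.

For a model map, $Z$ is holomorphic near $[-1,0]$, and every $Z$-orbit in this interval decreases to the fixed point $-1$. The multiplier of this point is
$$\theta=\theta(r)=\frac1{\rho(1+r)}.$$
Now let $U(z)=aze^{\xi(z)}$, with complex parameters $\nu=(r,a,\xi)$, and let $\Omega$ be the $\tau$-neighborhood of $I$ in $\fC$. An attracting fixed point and its Koenigs coordinate depend holomorphically on parameters. By compactness of $I$, there are $\tau,\kappa>0$ and $q<1$ such that
\begin{equation}\label{koenigs}
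Z^j(y)=y_\nu+\theta_\nu^j\big(K_\nu(y)+O(q^j)\big),\qquad j\ge0,
\end{equation}
uniformly for $r\in\Omega$, $|a-1/(1+r)|\le\kappa$, $\|\xi\|\le\kappa$ and $|y|<\kappa$. The fixed point $y_\nu$, the multiplier $\theta_\nu$ and the Koenigs coordinate $K_\nu(y)$ are bounded holomorphic functions, and $|\theta_\nu|\le q$.

We write $K$ for the Koenigs coordinate of the model map. For real $r$ we have $K(0)>0$ and $K'(0)>0$. Also, $\partial y_\nu/\partial a=-s(1+r)/(1-\theta)\neq0$ at the model map. After decreasing $\tau$ and $\kappa$, we may therefore assume the following for $r\in\Omega$ and $|y|<\kappa$:
\begin{itemize}
\item[a)] the numbers $r$, $\theta$, $K(0)$, $K'(0)$ and $K(y)-\theta^iK(0)$, $i\ge1$, lie in a fixed compact subset of the open right half-plane;
\item[b)] for $\xi=0$, the only zero of $a\mapsto1+y_\nu$ in the disk $|a-1/(1+r)|\le\kappa$ is a simple zero at the center;
\item[c)] $h$ is univalent on $\Omega$.
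\end{itemize}

\subsection{Approximation with integer coefficients}

\begin{lemma}\label{dense}
Let $J\subset(0,1)$ be a compact interval. The finite sums $\sum_{i\ge1} m_i\log(1-x^i)$ with $m_i\in\fZ$ are dense in $C^k(J)$.
\end{lemma}

\begin{proof}
Put $e_i(x)=\log(1-x^i)$. The norms $\|e_i\|$ in $C^k(J)$ decay exponentially. Given $\epsilon>0$, choose $i_0$ with $\sum_{i\ge i_0}\|e_i\|<\epsilon$.

Let $\varphi\in C^k(J)$. Approximating $x^{-i_0}\varphi$ by a polynomial, we approximate $\varphi$ by a linear combination of the powers $x^i$, $i\ge i_0$. If $\mu$ is the M\"obius function, then
$$x^i=-\sum_{j\ge1}\frac{\mu(j)}{j}\,e_{ij}(x),$$
with convergence in $C^k(J)$. Hence $\varphi$ is within $\epsilon$ of a finite real combination of the $e_i$, $i\ge i_0$. Rounding the coefficients to integers changes this combination by less than $\epsilon$.
\end{proof}

\subsection{Cross-ratio bounds}\label{crossratio}

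The facts recalled here are used only in Section \ref{none}; see \cite[Chapter IV]{MS}. The Poincar\'e metric of an interval $T=(x_1,x_2)$ has the density
$$p_T(x)=\frac1{x-x_1}+\frac1{x_2-x}.$$
If $J\subset T$ has Poincar\'e length $\ell$, and $J_\pm$ are the components of $T\setminus J$, then the cross-ratio $|T||J|/(|J_-||J_+|)$ equals $e^\ell-1$. If $x\in J$ is at Poincar\'e distances $d_1,d_2\in(0,\infty]$ from the ends of $J$, then
\begin{equation}\label{coth}
\frac{p_J(x)}{p_T(x)}=\frac12\Big(\coth\frac{d_1}2+\coth\frac{d_2}2\Big)\ge\frac4{d_1+d_2}.
\end{equation}

Let $\cP$ be the class of $C^1$-diffeomorphisms of intervals which increase no cross-ratio. It contains the affine maps and the root $z\mapsto z^s$, and it is closed under composition. Maps in $\cP$ do not expand Poincar\'e metrics. If $\psi\in\cP$ is increasing on $[0,z_*)$ and $\psi(0)=0$, then for $0<z<z_*$
\begin{equation}\label{herglotz}
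\frac{\psi'(z)}{\psi(z)}\le\frac1z+\frac1{z_*-z},\qquad
\psi(z)\le\psi'(0)\frac{zz_*}{z_*-z},\qquad
\psi'(0)\psi'(z)\ge\frac{\psi(z)^2}{z^2}.
\end{equation}
The first inequality compares the metrics of $(0,z_*)$ and $(0,\infty)$, and the second is its integral. The third is the cross-ratio inequality for $T=(0,z)$ as $J\to T$. If $\psi\in\cP$ on $(-1,z_*)$, then comparing the metrics of $(-1,z)$ and $(-\infty,\psi(z))$ at $0$ also gives
\begin{equation}\label{herglotz2}
\psi(z)\ge\psi'(0)\frac z{1+z},\qquad 0<z<z_*.
\end{equation}
These are real versions of the Herglotz bounds used in \cite{Eps} and \cite{GaW}.

A fixed $C^2$-diffeomorphism changes the cross-ratios in an interval $T$ by factors $e^{O(|T|)}$. Finally, we need the \emph{Koebe principle} \cite[Theorem IV.1.2]{MS}: if a $C^1$-diffeomorphism $\varphi$ onto an interval $D$ multiplies every cross-ratio by at least $c>0$, then the distortion of $\varphi^{-1}$ on a compact interval $J\subset\Int D$ is bounded in terms of $c$, $J$ and $D$ only.

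\section{Statement of results}\label{results}

Let $\cL$ be the set of Lorenz maps with $r\in\Int I$ and
$$U(z)=aze^{\xi(z)},\qquad V(z)=bze^{\eta(z)},\qquad(\xi,\eta)\in\cE.$$
We regard $\cL$ as a subset of the Banach space $\fR^3\times\cE$ of the data $(r,a,b,\xi,\eta)$. Open sets and derivatives in Theorems A and B refer to this space. Put
$$\cX=\Int I\times\{\zeta\in\cE:\|\zeta\|<1\}.$$

\begin{thmA}
Let $\rho>1$, $k\ge1$ and $\varepsilon>0$, and let $G:I\to\Int I$ be a $C^k$ map. There exist a prime type $w$, a number $\delta>0$ and an open set $\cU\subset\cL$ such that:
\begin{itemize}
\item[i)] the set $\cW=\cT_w\cap\cU$ is a $C^k$ submanifold of codimension two, $R(\cW)\subset\cW$, and $F\mapsto(r,\xi/\delta,\eta/\delta)$ is a $C^k$-diffeomorphism of $\cW$ onto $\cX$;
\item[ii)] in these coordinates, the $C^k$ distance between $R|_\cW$ and $(r,\zeta)\mapsto(G(r),0)$ is less than $\varepsilon$;
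\item[iii)] $R$ is analytic near $\cW$, and in a suitable norm its derivative expands the two directions normal to $\cW$ by at least $1/\varepsilon$.
\end{itemize}
\end{thmA}

\begin{thmB}
Let $N\ge2$ and $m\ge1$.
\begin{itemize}
\item[i)] For every $\rho>1$ there is a prime type $w$ such that $\cT_w$ contains $N$ distinct hyperbolic periodic orbits of $R$ of exact period $m$. Each has two unstable directions and attracts a non-empty open subset of $\cT_w\cap\cL$. For $m=1$, the $N$ fixed points have pairwise different scaling factors $\lambda$.
\item[ii)] For every $\rho>1$ there are a prime type $w$ and a compact set $\Lambda\subset\cT_w\cap\cL$, with $R(\Lambda)=\Lambda$, on which $R$ has the one-sided full shift on $N$ symbols as a topological factor. For every $j\ge1$, the set $\Lambda$ contains at least $N^j$ fixed points of $R^j$.
\item[iii)] For a dense set of $\rho\in(1,\infty)$, there is an analytic fixed point of prime type at which the derivative of $R$ has the eigenvalue $1$.
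\end{itemize}
\end{thmB}

The last result holds among all $C^2$ Lorenz maps, with no assumption on $r$ or on the distortion.

\begin{thmC}
Let $\rho>1$, and let $N>\rho$ be an integer. For all sufficiently large $n$, the type $w$ given by
$$\alpha=01^n(10^n1)^N,\qquad\beta=10^n$$
is prime, and $\cT_w$ is non-empty but contains no fixed point of $R$.
\end{thmC}

The type in Theorem A is constructed in Section \ref{type}, and its renormalization equations are solved in Section \ref{solution}. Theorems A and B are proved in Section \ref{dynamics}. The proof of Theorem C, in Section \ref{none}, is independent of these three sections.

\section{Construction of the combinatorial type}\label{type}

The type depends on a large integer $n$, which is chosen last. We put $\delta=n^{-2}$. All estimates $O(\cdot)$ are uniform in the variables and in $n$, and $c$ denotes positive constants independent of $n$.

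We begin by replacing $a$ and $b$ with coordinates adapted to the critical orbits. Let $\cD$ be the set of pairs
$$X=(r,\xi,\eta)\in\Omega\times\cE_\fC,\qquad Y=(u,v)\in\fC^2,$$
with $\|(\xi,\eta)\|<2$ and $|Y|<2$.

\begin{lemma}\label{chart}
For large $n$ and $(X,Y)\in\cD$, there is exactly one pair $(a,b)$ with $|a-1/(1+r)|<\kappa$ such that $U(z)=aze^{\delta\xi(z)}$ and $V(z)=bze^{\delta\eta(z)}$ satisfy
$$Z^n(\delta u)=-1,\qquad V(1+\delta v)=r^\rho.$$
It is holomorphic on $\cD$, and $a=1/(1+r)+O(\delta)$, $b=r^\rho+O(\delta)$. Moreover,
\begin{equation}\label{run}
1+Z^j(y)=\theta^j\big(K(y)-\theta^{n-j}K(0)+O(1/n)\big),\qquad n/2\le j\le n,\quad |y|<\kappa.
\end{equation}
\end{lemma}

\begin{proof}
The equation for $b$ is explicit. By \eqref{koenigs}, the equation for $a$ has the form $1+y_\nu+O(q^n)=0$, where $\nu=(r,a,\delta\xi)$. This is an $O(\delta)$ perturbation of the equation in b) of Section \ref{linear}. Rouch\'e's theorem gives a unique solution, which is simple and lies within $O(\delta)$ of $1/(1+r)$.

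Consequently $K_\nu=K+O(\delta)$ and $\theta_\nu=\theta(1+O(\delta))$, so that $\theta_\nu^j=\theta^j(1+O(1/n))$ for $j\le n$. To obtain \eqref{run}, write $1+Z^j(y)=Z^j(y)-Z^n(\delta u)$ and apply \eqref{koenigs} to both terms.
\end{proof}

Suppose that $(X,Y)$ is real and $r\in I$. Then $U$ and $V$ have positive derivatives on $[0,M/2]$, and $U(M/2)>1$. The $Z$-orbit of any small real $y$ is decreasing. Hence $U$ and $V$ define a Lorenz map $F_{X,Y}$, with $f(-1)=Z^{n-1}(\delta u)\in(-1,0)$ and
\begin{equation}\label{uv}
f^n(-1)=\delta u,\qquad g(r)=\delta v.
\end{equation}
By \eqref{run} with $j=n-1$,
\begin{equation}\label{inside}
-1<Z^i(y)<-c\qquad\text{for }y\in[-\delta,\delta],\quad1\le i<n.
\end{equation}
Set
$$\cU=\{F_{X,Y}:X\in\cX,\ Y\in(-1,1)^2\}.$$
Near a map in $\cU$, the left hand sides of \eqref{uv} are analytic functions of the map. By the uniqueness in Lemma \ref{chart}, $\cU$ is open in $\fR^3\times\cE$, and $(X,Y)$ is an analytic chart on it.

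Our words will be made of blocks $10^j$ with $n/2\le j<n$. The inverse branch along such a block is $B_j=W\circ Z^j$. We extend it to complex data by
$$B_j(y)=r\theta^{sj}\Big(r^{-\rho}\theta^{-j}V\big(1+Z^j(y)\big)\Big)^s,$$
with principal powers. Likewise $W(y)=r(r^{-\rho}V(1+y))^s$ near $y=0$.

\begin{lemma}\label{block}
For $n/2\le j<n$, the function $B_j$ is holomorphic on $\cD\times\{|y|<\kappa\}$, and
\begin{equation}\label{Bj}
B_j(y)=r\theta^{sj}\Big(\big(K(y)-\theta^{n-j}K(0)\big)^s+O(1/n)\Big)=O(q^{sn/2}).
\end{equation}
With $A=A(r)=srK(0)^{s-1}K'(0)$, we have
\begin{equation}\label{dBj}
B_j'(y)=A\,\theta^{sj}\,(1-\theta^{n-j})^{s-1}\big(1+O(1/n)\big),\qquad|y|\le\delta.
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{Bj} follows from \eqref{run}, from $V(z)=r^\rho z(1+O(\delta))$, and from a) of Section \ref{linear}. Differentiate it in $y$, using the Cauchy estimate for the error term, to get \eqref{dBj}.
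\end{proof}

We now encode the map $G$ of Theorem A. Put $d=\lfloor\rho\rfloor+1$ and
$$H(r)=h(r)+\log\frac{srA^d}{K'(0)}.$$
This function depends only on $\rho$. Given integers $m_i$, $i\ge1$, of which finitely many are non-zero, and a real $t$, define $G_t$ on $I$ by
\begin{equation}\label{Gt}
h(G_t(r))=H(r)-(1-s)\sum_i m_i\log\big(1-\theta(r)^i\big)+t\log\theta(r).
\end{equation}
Choose $t_0\in(0,1]$ so that $h^{-1}(h\circ G+t\log\theta)$ maps $I$ into $\Int I$ for $|t|\le t_0$. The function $\theta$ is a diffeomorphism of $I$ onto a compact subinterval of $(0,1)$. By Lemma \ref{dense}, we can therefore fix the $m_i$ so that
\begin{equation}\label{approx}
\|G_0-G\|_{C^k}<\varepsilon/2,\qquad G_t(I)\subset\Int I\quad\text{for }|t|\le t_0.
\end{equation}

Let $n$ and $L$ be integers such that
$$t=sL-n$$
satisfies $|t|\le t_0$. By Dirichlet's theorem, there are such pairs with $n\to\infty$ and $t\to0$. Our type is
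\begin{equation}\label{words}
\alpha=01\,(10^{j_1})\cdots(10^{j_{p+d}}),\qquad\beta=10^n\,(10^{l_1})\cdots(10^{l_p}),
\end{equation}
where the lengths are chosen as follows. Put $m_i^\pm=\max(\pm m_i,0)$, $m^\pm=\sum_im_i^\pm$ and $\sigma=\rho/d\in(1/2,1)$. For each $i$, the list of the $j$'s contains $m_i^+$ entries $n-i$, and the list of the $l$'s contains $m_i^-$ such entries. We call the remaining entries \emph{fillers}. The fillers among the $l$'s equal $\lfloor\sigma n\rfloor$. Those among the $j$'s differ from each other by at most one, and are chosen so that
$$\sum_ij_i-\sum_il_i=L.$$
Since $L=d\sigma n+O(1)$, they equal $\sigma'n+O(1)$, where
$$\sigma'=\sigma+\frac{(m^--m^+)(1-\sigma)}{p+d-m^+}.$$
We fix $p>m^++m^-$, independently of $n$, so large that $\sigma'\in(1/2,1)$. For large $n$ all lengths then lie in $[n/2,n)$, and $\theta^{n-j}$ is exponentially small for every filler $j$.

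The type \eqref{words} is prime. Indeed, suppose that $\alpha=\alpha_0\beta_0\ldots$ and $\beta=\beta_0\alpha_0\ldots$ are concatenations of $\alpha_0$ and $\beta_0$. Then $\alpha_0$ is a prefix of $011\ldots$ which occurs in $\beta$. Since $\beta$ does not contain $11$, we get $\alpha_0=01$. But every $01$ in $\beta$ is followed by $00$, and neither $\alpha_0$ nor $\beta_0$ starts with $00$.

Put $P=B_{j_1}\circ\cdots\circ B_{j_{p+d}}$ and $Q=B_{l_1}\circ\cdots\circ B_{l_p}$, so that
$$\Psi=W\circ P,\qquad\Phi=Z^n\circ Q.$$
By \eqref{Bj}, each block maps $\{|y|<\kappa\}$ into $\{|y|<\delta\}$. For $|y|\le\delta$ we have $W'(y)=sr+O(\delta)$, and $(Z^n)'(y)=\theta^n(K'(0)+O(1/n))$ by \eqref{run}. The number of blocks is independent of $n$, so \eqref{dBj} gives, for $|y|\le\delta$,
\begin{equation}\label{derivs}
\begin{aligned}
\Psi'(y)&=srA^{p+d}\,\theta^{s\sum j_i}\prod_i(1-\theta^i)^{(s-1)m_i^+}\,\big(1+O(1/n)\big),\\
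\Phi'(y)&=K'(0)A^p\,\theta^{n+s\sum l_i}\prod_i(1-\theta^i)^{(s-1)m_i^-}\,\big(1+O(1/n)\big).
\end{aligned}
\end{equation}
In the quotient the exponent of $\theta$ is $sL-n=t$. Comparing with \eqref{Gt}, we arrive at the central estimate:
\begin{equation}\label{key}
\log\frac{a\,\Psi'(y)}{b\,\Phi'(y')}=h(G_t(r))+O(1/n),\qquad|y|,|y'|\le\delta.
\end{equation}
For complex $r$, the term $h(G_t(r))$ stands for the right hand side of \eqref{Gt}. Here and below, logarithms and powers are the holomorphic branches that are real for real data.

\section{Solution of the renormalization equations}\label{solution}

The coordinates $Y$ are strongly expanded by $R$. We therefore treat $X$ and $\hat Y$ as given, and solve $RF_{X,Y}=F_{\hat X,\hat Y}$ for $\hat X$, $Y$ and $\lambda$. This is the classical cross form of a map near a saddle.

Write $a,b$ for the functions of Lemma \ref{chart} at $(X,Y)$, and $\hat a,\hat b$ for their values at $(\hat X,\hat Y)$. The maps $P,Q,\Psi,\Phi$ are those of $(X,Y)$. Put
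$$\chi_-(z)=\Psi(\lambda\hat r)-\Psi(\lambda(\hat r-z)),\qquad\chi_+(z)=\Phi(\lambda(z-1))-\Phi(-\lambda).$$
Then \eqref{ends}--\eqref{ab} take the form
\begin{gather}
\label{s1}\delta u=Q(-\lambda),\qquad\delta v=P(\lambda\hat r),\qquad\lambda=\big(b\,\Phi'(-\lambda)/\hat b\big)^{1/(\rho-1)},\\
\label{s2}\hat r=h^{-1}\Big(h(\hat r)-\log\frac{\hat a}{\hat b}+\log\frac{a\,\Psi'(\lambda\hat r)}{b\,\Phi'(-\lambda)}\Big),\\
\label{s3}\hat\xi(z)=\frac1\delta\log\frac{\chi_-(z)}{z\chi_-'(0)}+\xi(\chi_-(z)),\qquad
\hat\eta(z)=\frac1\delta\log\frac{\chi_+(z)}{z\chi_+'(0)}+\eta(\chi_+(z)).
\end{gather}

Choose a convex neighborhood $\Omega'\subset\Omega$ of $I$ to which all the $G_t$, $|t|\le t_0$, extend holomorphically with values within $\tau/2$ of $I$. It does not depend on $n$.

\begin{prop}\label{cross}
Let $n$ be large, and let $(X,\hat Y)\in\cD$ with $r\in\Omega'$. The system \eqref{s1}--\eqref{s3} has exactly one solution $(\hat X,Y,\lambda)$ with
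\begin{equation}\label{ball}
|\hat r-G_t(r)|<\tau/2,\qquad\|\hat\zeta\|<2,\qquad|Y|<2,\qquad|\lambda|<\delta^2.
\end{equation}
It is holomorphic in $(X,\hat Y)$, and real for real data. Writing $\hat X=S(X,\hat Y)$ and $Y=T(X,\hat Y)$, we have
\begin{equation}\label{ST}
S(X,\hat Y)=(G_t(r),0)+O(1/n),\qquad T(X,\hat Y)=O(1/n).
\end{equation}
On $\cX\times[-1,1]^2$ these estimates also hold for the derivatives of any fixed order.
\end{prop}

\begin{proof}
We read the system as a fixed point problem on the product of balls \eqref{ball}, and estimate its right hand sides.

By \eqref{Bj} and \eqref{derivs}, the new values of $u$, $v$ and $\lambda/\delta^2$ given by \eqref{s1} are exponentially small. By Lemma \ref{chart}, $h(\hat r)-\log(\hat a/\hat b)=O(\delta)$. Together with \eqref{key}, this shows that the right hand side of \eqref{s2} is $G_t(r)+O(1/n)$.

For \eqref{s3}, observe that
$$\frac{\chi_-(z)}{z\chi_-'(0)}=\int_0^1\frac{\Psi'(\lambda\hat r-x\lambda z)}{\Psi'(\lambda\hat r)}\,dx,$$
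which is holomorphic also at $\lambda=0$. For $|z|<M$ the arguments of $\Psi'$ are $O(\delta^2)$. By \eqref{derivs}, $\log\Psi'$ varies by $O(1/n)$ on $\{|y|<\delta\}$. By the Schwarz lemma it varies by $O(\delta/n)$ on a concentric disk of radius $O(\delta^2)$. Also $\chi_-(z)=O(\delta^2)$ and $\xi(0)=0$. Hence the new value of $\hat\xi$ is $O(1/n)$. The same argument applies to $\hat\eta$.

Thus the right hand sides map the product \eqref{ball} holomorphically into the concentric product whose radii are smaller by a factor $O(1/n)$. By the Cauchy estimates, this map is a contraction on the closed product with half the radii. Its fixed point is unique and holomorphic in the data, and it is real for real data by symmetry. The last assertion follows from \eqref{ST} and the Cauchy estimates.
\end{proof}

Next we check that the real solutions are actual renormalizations.

\begin{lemma}\label{direct}
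Let $n$ be large, $X\in\cX$ and $\hat Y\in[-1,1]^2$. Put $\hat X=S(X,\hat Y)$ and $Y=T(X,\hat Y)$. Then $\hat X\in\cX$, and $F_{X,Y}$ is renormalizable of type $w$, with $RF_{X,Y}=F_{\hat X,\hat Y}$.
\end{lemma}

\begin{proof}
We have $\hat X\in\cX$ by \eqref{approx} and \eqref{ST}. By \eqref{s1} and \eqref{derivs},
$$0<\lambda=O(\theta^{n/(\rho-1)})=o(\theta^{sn}).$$
Let $x\in[-1,0)$ and $y=\hat f(x)\in[-1,\hat r)$. Equation \eqref{UV} says that $\lambda x=Z(\Psi(\lambda y))$. Follow the backward orbit of $\lambda y$ along $\alpha$. Its points strictly between $\lambda y$ and $\lambda x$ in time are of three kinds:
\begin{itemize}
\item points $Z^i(y')$ with $|y'|\le\delta$ and $1\le i<n$, which lie in $(-1,-c)$ by \eqref{inside};
\item values of blocks, which lie in $(c\theta^{sn},\delta)$ by \eqref{Bj};
\item the point $\Psi(\lambda y)$, which lies in $(c,r)$ because $\Psi(\lambda\hat r)=r$.
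\end{itemize}
They all belong to $[-1,r]$, have the signs prescribed by $\alpha$, and avoid $C=[-\lambda,\lambda\hat r]$. So $\lambda x$ follows $\alpha$, and its first return to $C$ is $\lambda\hat f(x)$.

For $x\in(0,\hat r]$ and $y=\hat g(x)$ we have $\lambda x=W(\Phi(\lambda y))$, and the argument is the same. The point of the third kind is now $\Phi(\lambda y)$, which lies in $(-1,-c)$ because $\Phi(-\lambda)=-1$.
\end{proof}

The converse is needed to describe all of $\cT_w\cap\cU$. Notice that it assumes no bound on $RF$.

\begin{lemma}\label{converse}
Let $n$ be large, and let $F=F_{X,Y}\in\cU$ be twice renormalizable of type $w$. Then $RF=F_{\hat X,\hat Y}\in\cU$, where $\hat X=S(X,\hat Y)$ and $Y=T(X,\hat Y)$.
\end{lemma}

\begin{proof}
\textit{Step 1).} The return interval is small. The word $\alpha$ starts with $011$, so $g(f([-\lambda,0)))$ lies to the right of $C$. Hence $\lambda\hat r\le g(r)=\delta v$ and $f(-\lambda)\ge W(0)$. The second inequality gives
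$$\lambda^\rho\le U\big(W(\delta v)-W(0)\big)=O(\delta v).$$
By \eqref{ends}, $\delta v=P(\lambda\hat r)$, which is exponentially small. So are $\lambda$ and $\lambda\hat r$.

It now follows from \eqref{UV}, as in the proof of Proposition \ref{cross}, that $\hat U(z)=\hat aze^{\delta\hat\xi(z)}$ and $\hat V(z)=\hat bze^{\delta\hat\eta(z)}$ on $\{|z|<M\}$, with $\|\hat\zeta\|=O(1/n)$. In the same way, $\hat U(z)=\hat az(1+o(1))$ and $\hat V(z)=\hat bz(1+o(1))$ on $[0,1+\hat r]$. By \eqref{ab} and \eqref{key},
\begin{equation}\label{ratio}
\log(\hat a/\hat b)=h(G_t(r))+O(1/n).
\end{equation}

\smallskip
\textit{Step 2).} The map $RF$ is close to a model map. Since it is renormalizable of type $w$, the numbers $z_1=\hat r-\hat f(-1)$ and $z_2=1+\hat g(\hat r)$ satisfy $\hat r\le z_1\le1+\hat r$ and $1\le z_2\le1+\hat r$. From $\hat U(z_1)=1$ and $\hat V(z_2)=\hat r^\rho$ we get
$$\frac{1+o(1)}{1+\hat r}\le\hat r^\rho\,\frac{\hat a}{\hat b}\le(1+o(1))\,\frac{1+\hat r}{\hat r}.$$
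By \eqref{ratio}, $\hat r$ is bounded away from $0$ and $\infty$, and then so are $\hat a$ and $\hat b$.

Consider any limit of such maps $RF$ as $n\to\infty$. It has the form
$$f_\infty(x)=r_\infty-|x|^\rho/a_\infty,\qquad g_\infty(x)=-1+x^\rho/b_\infty.$$
The function $f_\infty(x)-x$ is concave on $[-1,0]$, non-negative at $-1$ and positive at $0$. So the only $f_\infty$-orbit that can stay in $[-1,0]$ is the constant orbit $-1$. By \eqref{words}, the orbits of $-1$ and of $g_\infty^2(r_\infty)$ do stay there. Therefore $f_\infty(-1)=-1$ and $g_\infty(r_\infty)=0$, and the limit is a model map. Consequently, uniformly in $F$,
$$\hat a=\frac1{1+\hat r}+o(1),\qquad\hat b=\hat r^\rho+o(1),\qquad\hat r=G_t(r)+o(1),$$
the last by \eqref{ratio}. In particular $\hat X=(\hat r,\hat\zeta)\in\cX$, and \eqref{koenigs} applies to $\hat Z$.

\smallskip
\textit{Step 3).} Let $x$ be either $\hat f^n(-1)$ or $\hat g(\hat r)$. Its itinerary starts with $10^j$ for some $j\ge n/2$, so $\hat g(x)\le\hat Z^{j-1}(0)$. Also $\hat Z^n(0)\le-1$, since $\hat f^n(-1)\ge0$. Hence
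$$0\le1+\hat g(x)\le\hat Z^{j-1}(0)-\hat Z^n(0)=O(q^{n/2}),$$
and $x$ is exponentially small. Thus $\hat Y=\delta^{-1}(\hat f^n(-1),\hat g(\hat r))$ lies in $(-1,1)^2$, and $RF=F_{\hat X,\hat Y}$ by the uniqueness in Lemma \ref{chart}. Finally, $(\hat X,Y,\lambda)$ satisfies \eqref{s1}--\eqref{s3} and \eqref{ball}, so it is the solution given by Proposition \ref{cross}.
\end{proof}

\section{Dynamics inside the topological class}\label{dynamics}

\begin{proof}[Proof of Theorem A]
\textit{Step 1).} We construct an invariant graph. Let $\cG$ be the set of maps $\Gamma:\cX\to\fR^2$ whose derivatives of orders $0,\ldots,k$ are bounded by $1$, and whose $k$-th derivative is $1$-Lipschitz. This set is complete in the uniform metric \cite[Lemma 6.1.6]{Hen}.

By \eqref{ST}, $\partial S/\partial\hat Y=O(1/n)$. So for $\Gamma\in\cG$ and $X\in\cX$ the equation
$$\hat Y=\Gamma(S(X,\hat Y))$$
has a unique solution $\hat Y_\Gamma(X)\in[-1,1]^2$. By implicit differentiation, the derivatives of $\hat Y_\Gamma$ up to order $k$, and the Lipschitz constant of the last one, are bounded independently of $n$ and $\Gamma$. Moreover, $\sup|\hat Y_{\Gamma_1}-\hat Y_{\Gamma_2}|\le2\sup|\Gamma_1-\Gamma_2|$. Since $T$ and its derivatives are $O(1/n)$, the transform
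$$\Gamma\mapsto T(\,\cdot\,,\hat Y_\Gamma(\cdot))$$
is a contraction of $\cG$ for large $n$. Let $\Gamma$ be its fixed point, and let $\cW\subset\cU$ be the graph $\{F_{X,\Gamma(X)}:X\in\cX\}$.

By Lemma \ref{direct}, every map in $\cW$ is renormalizable of type $w$, and $R(\cW)\subset\cW$. Hence $\cW\subset\cT_w$. In the coordinate $X$, the operator $R|_\cW$ is
$$X\mapsto S(X,\hat Y_\Gamma(X))=(G_t(r),0)+O(1/n)$$
in the $C^k$ norm. Taking $n$ large and $t$ small, we obtain ii) from \eqref{approx}.

\smallskip
\textit{Step 2).} Suppose that $\hat X=S(X,\hat Y)$ and $Y=T(X,\hat Y)$. Then
$$|\hat Y-\hat Y_\Gamma(X)|\le|\hat Y-\Gamma(\hat X)|+\tfrac12|\hat Y-\hat Y_\Gamma(X)|.$$
Since $\Gamma(X)=T(X,\hat Y_\Gamma(X))$, it follows that
\begin{equation}\label{expand}
|Y-\Gamma(X)|\le O(1/n)\,|\hat Y-\Gamma(\hat X)|.
\end{equation}
If $F\in\cT_w\cap\cU$, then by Lemma \ref{converse} its whole orbit lies in $\cU$, and \eqref{expand} holds at every step. As $|Y-\Gamma(X)|\le2$ on $\cU$, we conclude that $F\in\cW$. This proves i).

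\smallskip
\textit{Step 3).} Near a map in $\cW$, the equations \eqref{ends} determine $\lambda$ and $\hat r$ analytically, because $\Psi'$ and $\Phi'$ do not vanish. Then \eqref{UV} defines an analytic map into the open set $\cU$. By continuity the resulting data satisfy \eqref{ball}, so they are related by $S$ and $T$. By Lemma \ref{direct}, this analytic map is $R$. Now iii) follows from \eqref{expand}, with $Y-\Gamma(X)$ as the normal coordinate.
\end{proof}

\begin{proof}[Proof of Theorem B]
i) Take $Nm$ disjoint closed intervals $I_i\subset\Int I$, and a permutation $\pi$ of their indices with $N$ cycles of length $m$. Let $G$ map $I_i$ to the midpoint of $I_{\pi(i)}$, and apply Theorem A with $k=1$ and a small $\varepsilon$. Then $R|_\cW$ maps $I_i\times\{\|\zeta\|\le1/2\}$ into the interior of the corresponding set over $I_{\pi(i)}$, with derivative of norm at most $\varepsilon$. This gives $N$ cycles of exact period $m$, each attracting in $\cW$. By Theorem A iii) they are hyperbolic, with exactly two unstable directions.

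By \eqref{s1} and \eqref{derivs}, the scaling factor of a map in $\cW$ satisfies
$$(\rho-1)\log\lambda=\Big(n+s\sum_il_i\Big)\log\theta(r)+O(1).$$
The function $\theta$ is strictly monotone. So for $m=1$ and large $n$, the fixed points over different intervals $I_i$ have different scaling factors.

\smallskip
ii) Take disjoint closed intervals $I_1,\ldots,I_N$ in the interior of a closed interval $J\subset\Int I$. Let $G$ map each $I_i$ onto $J$ with $|G'|\ge3$. By Theorem A we can write $R|_\cW$ as $X\mapsto(G(r)+e_1(X),e_2(X))$, with $e_1$ and $e_2$ small in $C^1$.

Fix a sequence $(i_j)\in\{1,\ldots,N\}^\fZ$. The orbits $X_j=(r_j,\zeta_j)$, $j\in\fZ$, with $r_j\in I_{i_j}$ and $\|\zeta_j\|\le1/2$ are the solutions of
$$r_j=(G|_{I_{i_j}})^{-1}\big(r_{j+1}-e_1(X_j)\big),\qquad\zeta_j=e_2(X_{j-1}).$$
The right hand sides define a contraction in the supremum norm, so there is exactly one such orbit. Each equation involves only neighboring indices, so $X_0$ depends continuously on $(i_j)$ in the product topology. The set $\Lambda$ of these points $X_0$ is compact, and $R(\Lambda)=\Lambda$. The map $X_0\mapsto(i_j)_{j\ge0}$ is the required factor map. By uniqueness, periodic sequences give periodic orbits.

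\smallskip
iii) Fix an exponent $\rho_0$ and a closed interval $J\subset\Int I$. Choose $G$ so that $h\circ G-h$ is non-positive on $J$, negative at its ends, and zero at an interior point. Recall that $\log\theta<0$. Taking $t_0$ small, and then $G_0$ close to $G$, we can arrange that $h\circ G_t-h$ is
\begin{itemize}
\item negative at the ends of $J$ for all $|t|\le t_0$;
\item negative on $J$ for $t=t_0$;
\item positive somewhere in $J$ for $t=-t_0$.
\end{itemize}
Let $n$ be large, and build the words \eqref{words} for $\rho_0$ with $L=\lfloor\rho_0n\rfloor$. Keep these words, and vary the exponent by setting
$$\rho=\frac L{n+t}=\rho_0+O(1/n),\qquad|t|\le t_0,$$
so that $sL-n=t$. The estimates of Sections \ref{linear}, \ref{type} and \ref{solution} are uniform for $\rho$ near $\rho_0$, and all the functions in them depend continuously on $\rho$. So they apply to this family.

For given $r\in J$ and $t$, the contraction principle and \eqref{ST} give unique $\zeta$ and $Y$ such that $X=(r,\zeta)$ satisfies $T(X,Y)=Y$ and $S(X,Y)=(\hat r,\zeta)$ for some $\hat r$. The functions $\zeta$, $Y$ and $\hat r$ are continuous in $(r,t)$ and smooth in $r$. For large $n$, the function $\omega(r,t)=h(\hat r)-h(r)$ has the three sign properties listed above.

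Let $t_*$ be the largest $t$ with $\max_J\omega(\cdot,t)\ge0$. For $t=t_*$ this maximum is $0$, and it is attained at an interior point $r_*$. Thus $\hat r=r$ and $\partial\hat r/\partial r=1$ at $(r_*,t_*)$. By Lemma \ref{direct}, $R$ maps the curve $r\mapsto(r,\zeta,Y)$ to the curve $r\mapsto(\hat r,\zeta,Y)$. So its point over $r_*$ is fixed, and its tangent vector there is an eigenvector with eigenvalue $1$. The corresponding exponent tends to $\rho_0$ as $n\to\infty$.
\end{proof}

If $R^jF$ converges to a fixed point with scaling factor $\lambda$, then the $j$-th return interval of $F$ has length $\lambda^{j+o(j)}$. Its ends belong to the critical orbits. Hence, for two maps in the basins of different fixed points in i), the natural correspondence between the critical orbits is not even bi-Lipschitz, although both maps have a priori bounds.

\section{Non-existence of a renormalization fixed point}\label{none}

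In this section we prove Theorem C. Let $w$ be the type defined there, with $n\ge5$. It is prime, because $\beta$ does not contain $01$.

To see that it occurs, order words lexicographically with $0<*<1$, and consider the words $\gamma*$, where $\gamma$ is a proper suffix of $\alpha$ or of $\beta$. The largest is $1^n(10^n1)^N*$, and the smallest is $0^n*$. Place disjoint intervals on the line in this order, with $C$ labelled by $*$. Map each of the others affinely onto the interval whose label lacks its first letter, and map the negative and positive parts of $C$ into the largest and the smallest interval. This assignment is increasing on each side of $0$. By interpolation it gives Lorenz maps of type $w$ with any prescribed renormalization, so every iterate of the type occurs. By \cite[Theorems 1.6 and 1.9, Proposition 3.3]{MM}, these iterates then occur on non-empty nested compact sets of parameters in any monotone family of exponent $\rho$. Hence $\cT_w\neq\emptyset$.

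\begin{lemma}\label{classP}
If $F$ is a fixed point of type $w$, then $U,V\in\cP$.
\end{lemma}

\begin{proof}
Let $C_j=\lambda^j[-1,r]$, and let $\Lambda_j$ be the union of the forward images of $C_j$. These sets decrease, and $\Lambda_{j+1}\cap C_j=\lambda^j\Lambda_1$. The points of the interval $J_0=W(Z((0,W(0))))$ have itineraries starting with $1010$. This word does not occur in any concatenation of $\alpha$ and $\beta$, so $J_0\cap\Lambda_1=\emptyset$. The closure of $J_0$ lies in the interiors of the ranges of both $f$ and $g$.

Let $D=[f(-1),r]$, and let $n_j$ be the return time of the negative part $C_j^-$ of $C_j$. For $0\le i<n_j$ and $y\in D$, let $\psi_{j,i}(y)$ be the $i$-th preimage of $\lambda^jy$ along the orbit of $C_j^-$. For fixed $j$, the intervals $\psi_{j,i}(D)$ have disjoint interiors. So their total length is at most $1+r$, and the maps $\psi_{j,i}^{-1}$ multiply cross-ratios by at least a uniform constant. By the Koebe principle, the $\psi_{j,i}$ have uniformly bounded distortion on any compact interval $J$ with $J_0\subset J\subset\Int D$.

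The intervals $\psi_{j,i}(J_0)$ lie in $\Lambda_j\setminus\Lambda_{j+1}$, since $\Lambda_{j+1}$ is forward invariant and misses $\lambda^jJ_0$. Therefore
$$\sum_i|\psi_{j,i}(J)|=O\big(|\Lambda_j|-|\Lambda_{j+1}|\big)\to0\qquad\text{as }j\to\infty.$$
Now $U(r-y)=\lambda^{-\rho j}U(r-\psi_{j,n_j-1}(y))$. For $y\in J$, the right hand side is a composition of affine maps, of roots, and of $U$ and $V$ acting on intervals of lengths $|\psi_{j,i}(J)|$. It multiplies cross-ratios by at most $\exp O(\sum_i|\psi_{j,i}(J)|)$, which tends to $1$. Hence $U\in\cP$. The proof for $V$ uses the positive part of $C_j$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that there is a fixed point for infinitely many $n$. Limits below are taken along these $n$. We have
$$\Phi=Z^n,\qquad\Psi=W^n\circ B^N,\qquad B=W\circ Z^n\circ W,$$
and \eqref{ab} gives
\begin{equation}\label{balance}
\Psi'(\lambda r)=\Phi'(-\lambda)=\lambda^{\rho-1}.
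\end{equation}
We will show that $\Psi'(\lambda r)$ is in fact much smaller.

Put $x_j=W^j(0)$. The word $\beta$ starts with $10$, so $\lambda r\le x_1$. The map $B$ sends $(-1,g(r)]$ into $(0,x_1)$. The fixed point equations
\begin{equation}\label{fixed}
\lambda W(y)=W(Z^n(\lambda y)),\qquad\lambda Z(y)=Z(\Psi(\lambda y))
\end{equation}
extend $W$ to a map $[-1,r/\lambda)\to[0,r/\lambda)$, and $Z$ to a map $(-1/\lambda,r]\to(-1/\lambda,0]$. By \eqref{UV} and Lemma \ref{classP}, the corresponding extensions of $V$ to $[0,z_*)$, $z_*=1+r/\lambda$, and of $U$ to $[0,r+1/\lambda)$ belong to $\cP$. With $y_0=B^N(\lambda r)\in(0,x_1)$ we have $r=W^n(y_0)$, and so
$$\lambda r\le x_1<x_2<\cdots<x_{n-1}<g(r)<x_n<r<x_{n+1}.$$

\smallskip
\textit{Step 1).} We show that $\lambda\to0$. Use the Poincar\'e metric of $T=(0,r/\lambda)$. In it, $[\lambda r,r]$ has length $\ell=\log(1+1/\lambda)\ge\log2$. Let $\ell_j$ be the length of $[x_j,x_{j+1}]$. Since $W$ maps $T$ into itself and belongs to $\cP$, the $\ell_j$ do not increase. Hence $\ell_n\le\ell_{n-1}\le\ell/(n-1)$.

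It follows that $\lambda r$ is at distance at least $\ell/2$ from $g(r)$. For $J=(0,g(r))$, formula \eqref{coth} then gives $p_J(\lambda r)\le4p_T(\lambda r)$. The map $\Psi$ sends $J$ into $J'=(x_n,x_{n+1})$, and $p_{J'}(r)\ge4p_T(r)/\ell_n$ by \eqref{coth}. Therefore
$$\lambda^{\rho-1}=\Psi'(\lambda r)\le\frac{p_J(\lambda r)}{p_{J'}(r)}\le\ell_n\frac{p_T(\lambda r)}{p_T(r)}=\frac{\ell_n}{\lambda(1+\lambda)},$$
and
\begin{equation}\label{small}
\lambda^\rho\le\ell_{n-1}\le\frac{\log(1+1/\lambda)}{n-1}.
\end{equation}
Thus $\lambda\to0$. From now on $\lambda\le1/2$, and $\lambda^{o(1)}$ denotes a positive quantity whose logarithm is $o(|\log\lambda|)$.

\smallskip
\textit{Step 2).} We show that $r=\lambda^{o(1)}$. By the first inequality in \eqref{herglotz},
\begin{align*}
W'(x)&\le W(x)\Big(\frac1{1+x}+\frac\lambda{r-\lambda x}\Big)\le r+2\lambda,&&x\in[0,g(r)],\\
Z'(y)&\le|Z(y)|\Big(\frac1{r-y}+\frac\lambda{1+\lambda y}\Big)\le\frac1r+2\lambda,&&y\in[f(-1),0].
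\end{align*}
So $x_n-x_{n-1}\le(r+2\lambda)^{n-1}x_1$. Since $p_T\le2/x_1$ on $[x_1,r]$, we get from \eqref{small} and \eqref{balance}
$$\lambda^\rho\le2(r+2\lambda)^{n-1},\qquad\lambda^{\rho-1}\le(r^{-1}+2\lambda)^n.$$
Both $r+2\lambda$ and $r^{-1}+2\lambda$ are therefore at least $\lambda^{(\rho+1)/(n-1)}$, which proves the claim. In particular $z_*/(1+r)\to\infty$.

\smallskip
\textit{Step 3).} We show that $b=\lambda^{o(1)}$, and that $W$ and $W'$ are $\lambda^{o(1)}$ uniformly on $[0,r]$. The map $\chi(z)=1+Z^n(\lambda(z-1))$ belongs to $\cP$ on $(-1,z_*)$. It satisfies $\chi(0)=0$ and $\chi'(0)=\lambda^\rho$, and $V\circ\chi=\lambda^\rho V$ on $[0,1]$. By \eqref{herglotz} and \eqref{herglotz2},
$$\frac{\lambda^\rho z}{1+z}\le\chi(z)\le\frac z2,\qquad0\le z\le1.$$
Hence $\chi^j(1)\le2^{-j}$, and then $\chi^j(1)\ge e^{-2}\lambda^{\rho j}$. Consequently
$$b=\lim_{j\to\infty}\frac{\lambda^{\rho j}V(1)}{\chi^j(1)}\le e^2V(1).$$
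Together with the second inequality in \eqref{herglotz}, this gives
$$e^{-2}b\le V(z)\le2b(1+r),\qquad1\le z\le1+r.$$
But $V(1+g(r))=r^\rho$. So $b=\lambda^{o(1)}$, and $V=\lambda^{o(1)}$ on $[1,1+r]$. The first and third inequalities in \eqref{herglotz} give the same for $V'$, and the claim follows. In particular,
$$x_1=\lambda^{o(1)},\qquad r-x_2\ge x_3-x_2=W^2(x_1)-W^2(0)=\lambda^{o(1)}.$$

\smallskip
\textit{Step 4).} Let $y\in[0,x_1]$. By \eqref{fixed}, $B(y)=\lambda W(W(y)/\lambda)$. The point $z=1+W(y)/\lambda$ satisfies
$$z\ge\frac{x_1}\lambda=\lambda^{-1+o(1)},\qquad\frac{z_*}{z_*-z}\le\frac{\lambda+r}{r-x_2}=\lambda^{o(1)}.$$
By \eqref{herglotz},
$$B'(y)=W'(z-1)\,W'(y)\le b^sz^{s-1}\Big(\frac{z_*}{z_*-z}\Big)^{1+s}W'(y)\le\lambda^{1-s+o(1)}.$$
Also, since $W^{n-1}$ does not expand the metric of $T$,
$$(W^n)'(y_0)\le W'(y_0)\,\frac{p_T(W(y_0))}{p_T(r)}\le W'(y_0)\,\frac{2r}{x_1}=\lambda^{o(1)}.$$
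The $B$-orbit of $\lambda r$ stays in $[0,x_1]$, so \eqref{balance} yields
$$\lambda^{\rho-1}=\Psi'(\lambda r)\le\lambda^{N(1-s)+o(1)}.$$
This is impossible, because $\lambda\to0$ and $N(1-s)=N(\rho-1)/\rho>\rho-1$.
\end{proof}

\end{document}
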